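\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\p}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Ncal}{\mathcal{N}}
\newcommand{\Kcal}{\mathcal{K}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title{Optimal blow-up of the gradient for arbitrary inclusions in every dimension, and the $L^p$ spectrum of the Neumann--Poincar\'e operator}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In a composite with many inclusions, the gradient of the potential can be arbitrarily large even at finite contrast. We determine the worst possible blow-up in every dimension. If the contrast is $\Lambda$, the volume where the gradient exceeds $t$ is $O(t^{-q})$ with $q=2\sqrt\Lambda/(\sqrt\Lambda-1)$, whatever the inclusions are, and finite families of disjoint balls attain this order. This extends the planar theorem of Astala and Leonetti--Nesi. We also find the optimal exponent for power-law materials, that is, for the $m$-Laplacian with a measurable coefficient, and the optimal bound for the $L^p$ spectral radius of the Neumann--Poincar\'e operator of an arbitrary inclusion. The proofs rest on a level-set inequality obtained from an obstacle problem.
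\end{abstract}

\noindent{\footnotesize {\bf Mathematics subject classification}: 35B65, 35J25, 35J92, 42B20}

\section{Introduction}

Let $D$ be a bounded measurable set in $\R^d$, $d\ge2$. It represents a family of inclusions of conductivity $k$, $0<k\ne1<\infty$, in a matrix of conductivity $1$. Put $\sigma=k\chi_D+\chi_{\R^d\setminus D}$. Given a harmonic function $h$ in $\R^d$, let $u$ solve
\begin{equation}\label{main}
\nabla\cdot\sigma\nabla u=0\quad\text{in }\R^d,\qquad \nabla(u-h)\in L^2(\R^d).
\end{equation}
We ask how large $\nabla u$ can be, and on how large a set, in terms of $k$ alone.

The case of two smooth inclusions at a small distance $\epsilon$ has been studied extensively. For fixed $k$ the gradient is bounded independently of $\epsilon$ \cite{LV}. For $k=\infty$ or $k=0$ it may blow up, and the rates are known \cite{BLY,DLY}; see the survey \cite{DY}, and \cite{GN} for power-law materials. Ammari, Ciraolo, Kang, Lee and Yun \cite{ACKLY} described the planar blow-up by an eigenfunction of the Neumann--Poincar\'e (NP) operator. Their motivation was the failure of composites, and they raised the question of the dependence on $k$.

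The constants in these results depend on the number, sizes and shapes of the inclusions. Without such information the gradient is unbounded even for fixed $k$, and one has to measure the size of the set where it is large. Let $\Lambda=\max\{k,1/k\}$. Meyers \cite{Me} showed that $\nabla u\in L^p_{\rm loc}$ for some $p>2$, and Milton \cite{Mi} predicted the threshold from laminates. In the plane the threshold is
\begin{equation}\label{q2}
q=\frac{2\sqrt\Lambda}{\sqrt\Lambda-1}.
\end{equation}
This was proved by Leonetti and Nesi \cite{LN} using Astala's area distortion theorem \cite{As}, and it is optimal for two isotropic phases \cite{Fa,AFS}. The proof uses quasiconformal mappings and is confined to $d=2$. For $d\ge3$ the same value has been the expected answer, and Iwaniec and Sbordone \cite{IS} obtained smaller exponents independent of $d$.

Our purpose is to settle this question in all dimensions, endpoint included, and to do the same for power-law materials.

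\begin{thm}\label{thm1}
Let $d\ge2$ and let $q$ be given by \eqref{q2}. There is a constant $C$, depending only on $k$, such that the solution to \eqref{main} satisfies
\begin{equation}\label{up}
\big|\{|\nabla(u-h)|>t\}\big|\le C\,|D|\left(\frac{\|\nabla h\|_{L^\infty(D)}}{t}\right)^q,\qquad t>0 .
\end{equation}
Conversely, let $h=x_1$. There is $c=c(d,k)>0$ such that for every $t\ge1$ there is a finite union $D$ of disjoint closed balls with
\begin{equation}\label{low}
\big|\{|\nabla(u-h)|>t\}\big|\ge c\,|D|\,t^{-q}.
\end{equation}
\end{thm}

Next let $1<m<\infty$ and consider
\begin{equation}\label{mlap}
\nabla\cdot\big(\sigma|\nabla u|^{m-2}\nabla u\big)=0,\qquad 1\le\sigma(x)\le\Lambda ,
\end{equation}
where $\Lambda>1$ and $\sigma$ is measurable. It is classical that $\nabla u\in L^p_{\rm loc}$ for some $p>m$ \cite{ME}. To our knowledge the optimal exponent for $m\ne2$ was unknown even in the plane. Let $q=q(\Lambda,m)$ be the unique root in $(m,\infty)$ of
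\begin{equation}\label{qm}
\left(\frac{q}{q-m}\right)^{m}\left(\frac{q-m+1}{q-1}\right)^{m-2}=\Lambda .
\end{equation}
For $m=2$ this is \eqref{q2}.

\begin{thm}\label{thm2}
Let $d\ge2$, $N\ge1$, and let $q$ be given by \eqref{qm}.
\begin{itemize}
\item[(i)] Every weak solution $u\in W^{1,m}(B_{2R};\R^N)$ to \eqref{mlap} in a ball $B_{2R}$ satisfies
\begin{equation}\label{local}
\frac{|\{x\in B_R:|\nabla u(x)|>t\}|}{|B_R|}\le \frac{C}{t^q}\left(\frac1{|B_{2R}|}\int_{B_{2R}}|\nabla u|^m\right)^{q/m},\qquad t>0,
\end{equation}
with $C=C(d,N,m,\Lambda)$. If $m=2$, this also holds when $\sigma(x)$ is a symmetric linear map of $\R^{N\times d}$ with eigenvalues in $[1,\Lambda]$.
\item[(ii)] There are a coefficient $\sigma$ with values in $\{1,\Lambda\}$ and a scalar weak solution to \eqref{mlap} in a cube such that $\nabla u\notin L^q_{\rm loc}$.
\end{itemize}
\end{thm}

Thus the threshold does not depend on the dimension. From \eqref{qm} one finds $q\sim4(m-1)/\ln\Lambda$ as $\Lambda\to1$, and $q-m\sim m(m-1)^{(2-m)/m}\Lambda^{-1/m}$ as $\Lambda\to\infty$.

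The linear result has a spectral form. Let $P=\nabla\Delta^{-1}\dv$ be the projection onto gradients, and define
\[
\Ncal_D=\tfrac12I-\chi_DP\chi_D\quad\text{on }L^p(D;\C^d).
\]
This is the volume form of the NP operator, and it makes sense for every measurable $D$. If $D$ is a Lipschitz domain, it induces the usual NP operator $\Kcal_D^*$ on the space $X_p$ of mean-zero elements of $B^{-1/p}_{p,p}(\p D)$; see Section \ref{secNP}. Put $p^*=\max\{p,p/(p-1)\}$.

\begin{thm}\label{thm3}
Let $1<p<\infty$, and let $\mathcal E_p$ be the closed region bounded by the ellipse with foci $\pm1/2$ and major semi-axis
\[
\rho_p=\frac14\left(p^*-1+\frac1{p^*-1}\right).
\]
For every $D$, the spectrum of $\Ncal_D$ on $L^p(D;\C^d)$ lies in $\mathcal E_p$. If $D$ is a Lipschitz domain, so does the spectrum of $\Kcal_D^*$ on $X_p$. For each $p\ne2$ there is a bounded countable union $D$ of disjoint balls such that both $\rho_p$ and $-\rho_p$ are in the spectrum of $\Ncal_D$.
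\end{thm}

For $p=2$ the ellipse degenerates to the classical interval $[-1/2,1/2]$. The spaces $X_p$ should not be confused with $L^2(\p D)$, on which the essential spectral radius can exceed $1/2$ \cite{CS}. We do not determine which non-real points of $\mathcal E_p$ occur.

Let us describe the method and its origin. The upper bounds come from one inequality for a curl-free field and a divergence-free field, Theorem \ref{key}. Its integrand is a form of Burkholder's function \cite{Bu}. For $d=2$ and scalar potentials, the inequality is the quasiconvexity statement proposed by \v Sver\'ak \cite{Sv} and by Baernstein and Montgomery-Smith \cite{BM}; see \cite{AIPS} for related results on quasiconformal maps. It implies $\|I-2P\|_{L^p\to L^p}\le p^*-1$ (Corollary \ref{norm}). For $d=2$ this is Iwaniec's conjecture on the Beurling transform \cite{Iw}, and for $d\ge3$ it is the case of $1$-forms in the conjecture of Iwaniec and Martin \cite{IM}.

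We prove the inequality by truncating the fields through an obstacle problem. The idea of using such a problem in place of the Calder\'on--Zygmund decomposition is taken from Ouyang, Spector and Stockdale \cite{OSS}, who obtained dimension-free weak $(1,1)$ bounds for the Riesz transforms in this way. We recall that it has since been used with vector-valued data for weak $(1,1)$ bounds of second-order transforms, and Lemma \ref{trunc} should be credited to that method. We cannot point to an earlier proof of Theorem \ref{key} or Corollary \ref{norm}. However, they are a short step from that method and may well have been found by others, so we claim no priority for them.

The norm bound gives the linear estimates below the threshold by a known argument \cite{IS}. It gives neither the endpoint nor the case $m\ne2$. For these we rescale the field and the flux differently at each level and integrate over the levels. The matching examples are staircase laminates, in the spirit of \cite{Mi,Fa,AFS} and, for the $m$-Laplacian, \cite{CT}.

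The plan of the paper is as follows. Section 2 fixes notation, and Section 3 proves the level-set inequality. The upper bounds are derived in Section 4 and shown to be optimal in Section 5. Section 6 treats the NP operator. The last section contains the construction of the laminates used in Section 5.

\section{Preliminaries}

Let $\T$ be a flat cubical torus of dimension $d$ and any side length, and let $\la f\ra$ be the mean of $f$ over $\T$. Fields take values in $\R^{N\times d}$ with the Euclidean norm, and differential operators act row by row. Let $m'=m/(m-1)$.

By a \emph{pair} we mean a curl-free field $E\in L^m$ together with a divergence-free field $B\in L^{m'}$. Pairs are defined on $\T$, and for $m=2$ also on $\R^d$. We write
\[
a=\tfrac12(E+B),\qquad b=\tfrac12(E-B),\qquad\text{so that }E\cdot B=|a|^2-|b|^2 .
\]
For a pair on $\T$, integration by parts gives
\begin{equation}\label{divcurl}
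\la E\cdot B\ra=\la E\ra\cdot\la B\ra .
\end{equation}

Define
\[
W(E,B)=(|a|+|b|-1)_+\,(|a|-|b|-1),\qquad V(E,B)=E\cdot B-2|a|+1 .
\]
Since $V=(|a|+|b|-1)(|a|-|b|-1)$, we have $W=V$ where $|a|+|b|\ge1$, while $W=0\le V$ elsewhere. Hence
\begin{equation}\label{WV}
W\le V\ \text{ everywhere},\qquad W\le0\ \text{ if }|a|\le1 .
\end{equation}
The function $W$ is continuous and equals either $0$ or $E\cdot B-|E+B|+1$. Therefore
\begin{equation}\label{Wlip}
|W(E,B)-W(E,B')|\le(|E|+1)\,|B-B'| .
\end{equation}
Also $W(E,B)=0$ if $|E|+|B|\le1$.

Let $A(\xi)=|\xi|^{m-2}\xi$. We use the standard inequalities
\begin{align}
|A(\xi+\eta)-A(\xi)|&\le\begin{cases}C|\eta|^{m-1},&m\le2,\\ C|\eta|(|\xi|+|\eta|)^{m-2},&m\ge2,\end{cases}\label{Acont}\\
(A(\xi)-A(\eta))\cdot(\xi-\eta)&\ge c\,(|\xi|+|\eta|)^{m-2}|\xi-\eta|^2.\label{Amon}
\end{align}

For $q>m$ put
\begin{equation}\label{ab}
\alpha=\frac{q-m}{q-1}\cdot\frac{q-m+1}{q},\qquad \beta=\frac{q-m}{q-m+1}\cdot\frac{q-1}{q}.
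\end{equation}
Both increase from $0$ to $1$ as $q$ runs over $(m,\infty)$. Equation \eqref{qm} is the same as
\begin{equation}\label{abL}
\alpha\beta^{m-1}=1/\Lambda ,
\end{equation}
so it has exactly one root. From now on $q$ is this root. Since
\[
1-\alpha=\frac{(m-1)(2q-m)}{q(q-1)},\qquad 1-\beta=\frac{2q-m}{q(q-m+1)},
\]
we also have
\begin{equation}\label{rate}
\frac1{1-\beta}+\frac{m-1}{1-\alpha}=q .
\end{equation}
For $m=2$, $\alpha=\beta=\Lambda^{-1/2}$.

\section{A level-set inequality}

We first truncate a pair so that $|a|\le1$, with a sharp bound on the set where it is changed.

\begin{lem}\label{trunc}
Let $(E,B)$ be a pair on $\T$ with $E,B\in L^2$ and $|\la a\ra|<1$. There are a measurable set $O\subset\T$ and a pair $(\widetilde E,\widetilde B)$ in $L^2$ with the same means as $(E,B)$, such that
\[
(\widetilde E,\widetilde B)=(E,B)\ \text{ a.e.\ off }O,\qquad \tfrac12|\widetilde E+\widetilde B|\le1\ \text{ a.e.},\qquad |O|\le\int_O|a| .
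\]
\end{lem}

\begin{proof}
Consider the convex functional
\[
J(v)=\int_\T\Big(\tfrac12|\nabla v|^2+|v|-a\cdot v\Big),\qquad v\in H^1(\T;\R^{N\times d}).
\]
By Poincar\'e's inequality,
\[
J(v)\ge\tfrac12\|\nabla v\|_2^2+|\T|\,(1-|\la a\ra|)\,|\la v\ra|-\|a\|_2\,C\|\nabla v\|_2 .
\]
So $J$ is coercive and has a minimizer $v$. Let $O=\{v\ne0\}$. The Euler--Lagrange equation is
\begin{equation}\label{obst}
-\Delta v+\mu=a,\qquad |\mu|\le1\ \text{ a.e.},\qquad \mu=v/|v|\ \text{ a.e.\ on }O .
\end{equation}
In particular $\Delta v\in L^2$, and so $v\in H^2$. Set
\[
\widetilde E=E+2\nabla\dv v,\qquad \widetilde B=B+2\Delta v-2\nabla\dv v .
\]
This is a pair with the same means as $(E,B)$, and $\frac12(\widetilde E+\widetilde B)=a+\Delta v=\mu$. The gradient of a Sobolev function vanishes a.e.\ on the zero set of the function. Applying this twice gives $\nabla^2v=0$ a.e.\ off $O$. So the two pairs agree a.e.\ off $O$.

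Finally, test \eqref{obst} with $v_\delta=v/(|v|^2+\delta^2)^{1/2}$. We have $\nabla v\cdot\nabla v_\delta\ge0$, because $v\mapsto(|v|^2+\delta^2)^{1/2}$ is convex. Hence $\int\mu\cdot v_\delta\le\int a\cdot v_\delta$, and letting $\delta\to0$ gives $|O|\le\int_O|a|$.
\end{proof}

\begin{thm}\label{key}
Every pair on $\T$ satisfies
\begin{equation}\label{jensen}
\la W(E,B)\ra\le W(\la E\ra,\la B\ra).
\end{equation}
Every pair on $\R^d$ satisfies $\int_{\R^d}W(E,B)\le0$.
\end{thm}

\begin{proof}
Suppose first that $E,B\in L^2(\T)$. If $|\la a\ra|+|\la b\ra|\ge1$, then \eqref{WV}, \eqref{divcurl} and $\la|a|\ra\ge|\la a\ra|$ give
\[
\la W(E,B)\ra\le\la V(E,B)\ra\le V(\la E\ra,\la B\ra)=W(\la E\ra,\la B\ra).
\]
Otherwise the right-hand side of \eqref{jensen} is zero and Lemma \ref{trunc} applies. By \eqref{divcurl}, $E\cdot B$ and $\widetilde E\cdot\widetilde B$ have the same integral over $\T$. They agree off $O$, so
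\[
\int_OE\cdot B=\int_O\widetilde E\cdot\widetilde B\le\int_O\tfrac14|\widetilde E+\widetilde B|^2\le|O| .
\]
Off $O$ we have $|a|\le1$. It follows from \eqref{WV} that
\[
\int_\T W\le\int_OV=\int_OE\cdot B-2\int_O|a|+|O|\le2|O|-2\int_O|a|\le0 .
\]

For a general pair on $\T$, mollify $E$ and $B$ and pass to the limit. This is allowed since $W$ is continuous and $|W|\le|E||B|+|E|+|B|+1$.

A pair on $\R^d$ is an $L^2$ limit of smooth compactly supported pairs. These have mean zero and can be placed on a large torus. Since $|W|\le2(|E|^2+|B|^2)$, we may again pass to the limit.
\end{proof}

\begin{cor}\label{norm}
For $1<p<\infty$, the norm of $I-2P$ on $L^p(\R^d;\C^d)$ is at most $p^*-1$.
\end{cor}

\begin{proof}
By duality we may assume $p>2$. Identify $\C^d$ with $\R^{2\times d}$. For $f\in L^2\cap L^p$, take $E=2Pf$ and $B=2Pf-2f$. Then $b=f$ and $a=(2P-I)f\in L^p$. A direct integration gives
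\[
\int_0^\infty t^{p-1}W(E/t,B/t)\,dt=\frac{2\,(|a|-(p-1)|b|)(|a|+|b|)^{p-1}}{p(p-1)(p-2)} .
\]
By Theorem \ref{key} and Fubini's theorem, the right-hand side has nonpositive integral over $\R^d$. It remains to apply Burkholder's pointwise inequality \cite{Bu}, valid for $p\ge2$:
\[
|a|^p-(p-1)^p|b|^p\le p\,(1-1/p)^{p-1}(|a|-(p-1)|b|)(|a|+|b|)^{p-1}.\qedhere
\]
\end{proof}

\section{Estimates of the gradient: proofs of the upper bounds}

In this section $\sigma$ is any coefficient allowed in Theorem \ref{thm2}(i). For $t>0$ define
\[
W_t(E,B)=t^m\,W\!\left(\frac Et,\frac{\alpha B}{t^{m-1}}\right).
\]
Call a pair \emph{centered} if it is defined on $\R^d$, or is defined on $\T$ and has zero means. By Theorem \ref{key}, every centered pair satisfies
\begin{equation}\label{Wt}
\int W_t(E,B)\le0\qquad\text{for all }t>0 .
\end{equation}
Let
\[
\varphi_1(\tau)=(1-\tau)(\alpha-\tau^{m-1}),\qquad\varphi_2(\tau)=(\beta-\tau)(1-\tau^{m-1}),\qquad0\le\tau\le1,
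\]
and extend both functions by zero to $\tau>1$.

\begin{lem}\label{point}
For each value of $\sigma$ and each $E\ne0$ there are $T>0$ and $i\in\{1,2\}$, independent of $t$, such that $|E|\le T\le C|E|$ and
\[
W_t(E,\sigma A(E))\ge T^m\varphi_i(t/T)\qquad\text{for all }t>0 .
\]
\end{lem}

\begin{proof}
Let $\sigma$ be a scalar. Put $X=|E|$, $Y=(\alpha\sigma)^{1/(m-1)}|E|$ and $T=\max\{X,Y\}$. For two vectors pointing in the same direction, $|a|+|b|$ and $|a|-|b|$ are the larger and the smaller of their lengths. Hence
\[
W_t(E,\sigma A(E))=(X-t)(Y^{m-1}-t^{m-1})\quad\text{for }t<T,
\]
and $W_t(E,\sigma A(E))=0$ for $t\ge T$. If $T=X$, then $Y^{m-1}\ge\alpha T^{m-1}$, and we take $i=1$. Otherwise $T=Y$, and $X\ge(\alpha\Lambda)^{-1/(m-1)}T=\beta T$ by \eqref{abL}. In this case we take $i=2$.

Now let $m=2$ and let $\sigma$ be symmetric. The eigenvalues of $\alpha\sigma$ lie in $[\alpha,1/\alpha]$. So $a=\frac12(I+\alpha\sigma)E$ and $b=\frac12(I-\alpha\sigma)E$ satisfy $|b|\le\frac{1-\alpha}{1+\alpha}|a|$. With $T=|a|+|b|$ this reads $|a|-|b|\ge\alpha T$. Therefore $W_t\ge(T-t)_+(\alpha T-t)=T^2\varphi_1(t/T)$.
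\end{proof}

The next lemma explains the choice of $\alpha$, $\beta$ and $q$. For $m<p\le q$ let
\[
\psi_{i,p}(\tau)=\int_0^\tau\varphi_i(s)\,s^{p-m-1}\,ds .
\]

\begin{lem}\label{psi}
Let $i\in\{1,2\}$. If $m<p<q$, then $\psi_{i,p}(\tau)\ge c_p\min\{\tau,1\}^{p-m}$ for all $\tau>0$, with $c_p>0$. Moreover $\psi_{i,q}\ge0$ everywhere, and $\psi_{i,q}(\tau)\ge c\,\tau^{q-m}$ for $0<\tau\le1/2$.
\end{lem}

\begin{proof}
By \eqref{ab},
\begin{align*}
\psi_{1,q}(1)&=\frac{\alpha}{(q-m)(q-m+1)}-\frac1{q(q-1)}=0,\\
\psi_{2,q}(1)&=\frac{(m-1)\beta}{(q-m)(q-1)}-\frac{m-1}{q(q-m+1)}=0 .
\end{align*}
Each $\varphi_i$ is positive on an interval $[0,s_i)$ and negative on $(s_i,1)$. So for $p<q$,
\[
\psi_{i,p}(1)=\int_0^1\varphi_i(s)\,s^{q-m-1}\big(s^{p-q}-s_i^{p-q}\big)\,ds>0 .
\]
For every $p\in(m,q]$, the function $\psi_{i,p}$ increases on $(0,s_i)$, strictly decreases on $(s_i,1)$, and is constant for $\tau\ge1$. Near zero it is asymptotic to $\varphi_i(0)\tau^{p-m}/(p-m)$. The assertions follow.
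\end{proof}

\begin{prop}\label{apriori}
Let $(E,B)$ be a centered pair and let $G=|B-\sigma A(E)|^{1/(m-1)}$. Then
\begin{align}
\|E\|_p&\le C_p\|G\|_p,\qquad m<p<q,\label{sub}\\
\sup_{t>0}\,t^q\,|\{|E|>t\}|&\le C\int G^{m-1}(|E|+G)^{q-m+1}.\label{end}
\end{align}
The constants depend only on $m$, $\Lambda$ and $p$.
\end{prop}

\begin{proof}
Let $T=T(x)$ and $i=i(x)$ be given by Lemma \ref{point}. Where $E=0$ we put $T=0$ and read all expressions containing $\varphi_i$ or $\psi_{i,p}$ as zero. Let $H=T+G$, and note that $T,G,H\in L^m$.

By \eqref{Wlip},
\[
|W_t(E,B)-W_t(E,\sigma A(E))|\le(|E|+t)\,G^{m-1}.
\]
Both terms on the left vanish if $t\ge C_0H$, where $C_0=C_0(m,\Lambda)$. So \eqref{Wt} and Lemma \ref{point} give
\[
\int T^m\varphi_i(t/T)\le C\int_{\{t<C_0H\}}G^{m-1}H,\qquad t>0 .
\]
Let $m<p\le q$. Multiply by $t^{p-m-1}$ and integrate over $0<t<L$. Fubini's theorem applies since $\varphi_i$ is bounded and $T\in L^m$. We obtain
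\begin{equation}\label{mono}
\int T^p\,\psi_{i,p}(L/T)\le C\int G^{m-1}H\min\{L,H\}^{p-m}.
\end{equation}

Suppose $p<q$. By Lemma \ref{psi}, the left-hand side of \eqref{mono} is at least $c_p\int T^m\min\{L,T\}^{p-m}$, and this integral is finite. Let $0<\delta<1$. Where $G\le\delta T$, the integrand on the right is at most $C\delta^{m-1}T^m\min\{L,T\}^{p-m}$. Elsewhere it is at most $C_\delta G^p$. Choose $\delta$ small, absorb the first part, and let $L\to\infty$. This proves \eqref{sub}.

Suppose $p=q$. By Lemma \ref{psi}, the left-hand side of \eqref{mono} is at least
\[
cL^{q-m}\int_{\{T\ge2L\}}T^m\ \ge\ cL^q\,|\{T\ge2L\}| .
\]
The right-hand side is at most $C\int G^{m-1}H^{q-m+1}$. This proves \eqref{end}.
\end{proof}

\begin{proof}[Proof of \eqref{up}]
We may assume $\|\nabla h\|_{L^\infty(D)}=1$. Let $k_0=\min\{1,k\}$, so that $\sigma/k_0$ takes values in $\{1,\Lambda\}$. The fields
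\[
E=\nabla(u-h),\qquad B=(\sigma\nabla u-\nabla h)/k_0
\]
form a pair on $\R^d$, and $G=|B-(\sigma/k_0)E|\le C\chi_D$. Fix $p$ with $\max\{2,q-1\}<p<q$. By \eqref{sub}, $\|E\|_p\le C|D|^{1/p}$. Then \eqref{end} and H\"older's inequality give
\[
t^q|\{|E|>t\}|\le C\int_D(|E|+1)^{q-1}\le C|D| .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}(i)]
By scaling we may assume $R=1$ and $\|\nabla u\|_{L^m(B_2)}=1$. Place $B_2$ in a torus of side $8$ and extend $\sigma$ by $1$.

Let $1\le r'<r\le2$ and $m\le p<q$, and suppose that $\nabla u\in L^p(B_r)$. Take $\eta\in C_c^\infty(B_r)$ with $0\le\eta\le1$ and $\eta=1$ on $B_{r'}$. Put $\zeta=\eta^{m'}$, so that both $\zeta$ and $\zeta^{m-1}=\eta^m$ are Lipschitz. Let $w$ be $u$ minus its mean over $B_r$, and set
\[
E=\nabla(\zeta w),\qquad B'=\sigma A(\zeta\nabla u),\qquad B=B'-\la B'\ra-\nabla\Delta^{-1}\dv B' .
\]
Then $(E,B)$ is a centered pair, and $E=\nabla u$ on $B_{r'}$. Moreover,
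\[
G^{m-1}\le\Lambda\,|A(\zeta\nabla u+w\otimes\nabla\zeta)-A(\zeta\nabla u)|+|\la B'\ra|+|\nabla\Delta^{-1}\dv B'| .
\]
By \eqref{mlap}, $\dv B'=\sigma A(\nabla u)\nabla(\eta^m)$. This lies in $L^{p/(m-1)}$, and $p/(m-1)>1$. So the last term above is controlled in $W^{1,p/(m-1)}$, while $w$ is controlled in $W^{1,p}(B_r)$. Sobolev's inequality, \eqref{Acont} and H\"older's inequality now give
\begin{equation}\label{gain}
\|G\|_{\tilde p}\le C\|\nabla u\|_{L^p(B_r)},\qquad\frac1{\tilde p}=\frac1p-\delta ,
\end{equation}
where $\delta\in(0,1/q)$ depends only on $d$, $m$ and $\Lambda$.

By \eqref{sub}, we obtain a bound for $\nabla u$ in $L^s(B_{r'})$ whenever $m<s\le\tilde p$ and $s<q$. Starting from $p=m$ and repeating this finitely many times, we get $\|\nabla u\|_{L^p(B_{3/2})}\le C_p$ for every $p<q$.

Now take $r=3/2$, $r'=1$, and $p<q$ so close to $q$ that
\[
\tilde p>q\qquad\text{and}\qquad\frac{m-1}{\tilde p}+\frac{q-m+1}{p}=\frac qp-(m-1)\delta\le1 .
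\]
Then $\|E\|_p+\|G\|_{\tilde p}\le C$. By H\"older's inequality the right-hand side of \eqref{end} is bounded, and \eqref{local} follows.
\end{proof}

\section{Optimality}

Here $N=1$ and $\sigma$ is a scalar function with values in $[1,\Lambda]$. We treat two problems together, and write $u_\sigma$ for the solution to \eqref{mlap} in either one.
\begin{itemize}
\item[(A)] $\Omega$ is a cube and $u_\sigma-x_1\in W^{1,m}_0(\Omega)$.
\item[(B)] $\Omega=\R^d$, $m=2$, $\sigma$ is constant outside a bounded set, and $\nabla(u_\sigma-x_1)\in L^2$.
\end{itemize}
The following lemma is proved in the last section.

\begin{lem}\label{lam}
For every $R>1$ there is a finitely supported probability measure $\nu_R$ on $(0,\infty)^2$ with the following properties.
\begin{itemize}
\item[(a)] Every atom $(\xi,\eta)$ satisfies $\eta=\xi^{m-1}$ or $\eta=\Lambda\xi^{m-1}$.
\item[(b)] $\nu_R\{\xi\ge\beta t\}\ge\frac12t^{-q}$ for $1\le t\le R$.
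\item[(c)] Let $U$ be a bounded open set and $\delta>0$. There are a Lipschitz function $\phi$ and a divergence-free field $Z$, compactly supported in $U$, with $|\nabla\phi|+|Z|\le C$, such that for each atom $(\xi,\eta)$,
\[
(e_1+\nabla\phi,\ \alpha^{-1}e_1+Z)=(\xi e_1,\eta e_1)
\]
on a subset of $U$ of measure at least $(1-\delta)\,\nu_R\{(\xi,\eta)\}\,|U|$. The constant $C$ does not depend on $U$ or $\delta$.
\end{itemize}
\end{lem}

It follows from (b) that
\begin{equation}\label{log}
\int\xi^q\,d\nu_R\ge\tfrac q2\,\beta^q\ln R .
\end{equation}
Note that $1<1/\alpha<\Lambda$ by \eqref{abL}. We now replace a region of the intermediate conductivity $1/\alpha$ by a fine mixture of the two phases.

\begin{prop}\label{insert}
Let $U\Subset\Omega$ be an open cube, let $\sigma=1/\alpha$ on $U$, and let $R>1$. There are coefficients $\sigma_j$, equal to $\sigma$ off $U$ and with values in $\{1,\Lambda\}$ on $U$, such that
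\begin{equation}\label{law}
\liminf_{j\to\infty}|\{x\in U:|\nabla u_{\sigma_j}|>t\}|\ge\int_U\nu_R\{\xi\,|\nabla u_\sigma(x)|>t\}\,dx,\qquad t>0 .
\end{equation}
Either one of the two phases in $U$, as we choose, can be taken to be a finite union of disjoint closed balls.
\end{prop}

\begin{proof}
We begin with a stability statement. Let
\[
E_j=\nabla u_\sigma+\nabla\phi_j,\qquad B_j=\sigma A(\nabla u_\sigma)+Z_j,
\]
where $\phi_j$ is Lipschitz, $Z_j$ is bounded and divergence-free, both are compactly supported in $U$, and $\nabla\phi_j$ is bounded in $L^m$. Since $B_j-\sigma_jA(\nabla u_{\sigma_j})$ is divergence-free,
\[
\int\sigma_j\big(A(\nabla u_{\sigma_j})-A(E_j)\big)\cdot(\nabla u_{\sigma_j}-E_j)=\int\big(B_j-\sigma_jA(E_j)\big)\cdot(\nabla u_{\sigma_j}-E_j).
\]
Together with \eqref{Amon} and the energy bound for $u_{\sigma_j}$, this shows that
\begin{equation}\label{stab}
\|B_j-\sigma_jA(E_j)\|_{m'}\to0\quad\Longrightarrow\quad\|\nabla u_{\sigma_j}-E_j\|_m\to0 .
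\end{equation}
The same argument with $\phi_j=0$ and $Z_j=0$ applies to any coefficient $\sigma$. It shows that $\nabla u_\sigma$ varies continuously in $L^m$ when $\sigma$ varies in $L^1$ of a fixed bounded set.

Divide $U$ into $j^d$ equal cubes, and let $F_j$ be the piecewise constant field formed by the means of $\nabla u_\sigma$ over these cubes. Then $F_j\to\nabla u_\sigma$ in $L^m(U)$. In each cube where $F_j\ne0$, apply Lemma \ref{lam}(c) with $\delta=1/j$, after rotating $e_1$ to the direction of $F_j$. Multiply the resulting $\phi$ by $|F_j|$ and $Z$ by $|F_j|^{m-1}$. This defines $\phi_j$ and $Z_j$ with
\[
|\nabla\phi_j|\le C|F_j|,\qquad|Z_j|\le C|F_j|^{m-1}.
\]
On the set corresponding to an atom $(\xi,\eta)$ put $\sigma_j=\eta/\xi^{m-1}$. Put $\sigma_j=1$ on the rest of $U$. The field
\[
\alpha^{-1}A(F_j)+Z_j-\sigma_jA(F_j+\nabla\phi_j)
\]
is bounded by $C|F_j|^{m-1}$, and it vanishes outside a fraction $1/j$ of each cube. So it tends to zero in $L^{m'}(U)$. By \eqref{Acont}, the same is true with $\nabla u_\sigma$ in place of $F_j$. Hence \eqref{stab} applies, and
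\[
\nabla u_{\sigma_j}-(F_j+\nabla\phi_j)\to0\quad\text{in }L^m(U).
\]
By construction, the distribution of $|F_j+\nabla\phi_j|$ on $U$ converges weakly to that of $\xi|\nabla u_\sigma(x)|$ under $d\nu_R\,dx$. The distribution of $|\nabla u_{\sigma_j}|$ has the same limit, which gives \eqref{law}.

Finally, by Vitali's covering theorem, every measurable subset of $U$ can be approximated in measure by finite unions of disjoint closed balls in $U$. The last assertion follows from the continuity of $\sigma\mapsto\nabla u_\sigma$.
\end{proof}

Integrating \eqref{law} against $qt^{q-1}dt$ and using Fatou's lemma and \eqref{log}, we get
\begin{equation}\label{big}
\liminf_{j\to\infty}\int_U|\nabla u_{\sigma_j}|^q\ge\tfrac q2\,\beta^q\ln R\int_U|\nabla u_\sigma|^q .
\end{equation}

\begin{proof}[Proof of \eqref{low}]
After dividing the conductivity by $\min\{1,k\}$, the matrix has one of the values $1$, $\Lambda$ and the inclusions have the other. In problem (B), let $\sigma=1/\alpha$ in the unit cube $U$, and let $\sigma$ have the matrix value outside $U$.

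The gradient $\nabla u_\sigma$ does not vanish identically on $U$. Otherwise $u_\sigma$ would be harmonic in $\R^d$, which forces $\nabla u_\sigma=e_1$. So $|\nabla u_\sigma|\ge c_0$ on a set $U_0\subset U$ of positive measure, for some $c_0\in(0,1]$.

Given $t\ge1$, take $R=2(t+1)/(\beta c_0)$. By Proposition \ref{insert} and Lemma \ref{lam}(b), there is a finite union $D\subset U$ of disjoint closed balls for which
\[
|\{|\nabla u|>t+1\}|\ge\tfrac14|U_0|\,R^{-q}.
\]
Since $|D|\le1$ and $|\nabla h|=1$, this proves \eqref{low}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}(ii)]
Consider problem (A), and fix an open cube $Q\Subset\Omega$. The coefficients with values in $\{1,\Lambda\}$ form a complete metric space under the $L^1$ distance. Let $\mathcal X$ be the subset on which $\nabla u_\sigma\not\equiv0$ in $Q$. It is open and contains $\sigma\equiv1$. By Fatou's lemma, the sets
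\[
\mathcal X_n=\{\sigma\in\mathcal X:\|\nabla u_\sigma\|_{L^q(Q)}\le n\}
\]
are closed in $\mathcal X$. By Baire's theorem it suffices to show that they have empty interior.

Let $\sigma\in\mathcal X$. Choose an arbitrarily small cube $U\subset Q$ on which $\nabla u_\sigma\not\equiv0$, and let $\tilde\sigma$ be $\sigma$ changed to $1/\alpha$ on $U$. Then $\nabla u_{\tilde\sigma}\not\equiv0$ on $U$, for otherwise $u_{\tilde\sigma}$ would solve the equation with coefficient $\sigma$ and would equal $u_\sigma$. Apply \eqref{big} to $\tilde\sigma$ with $R$ large. This gives an element of $\mathcal X\setminus\mathcal X_n$ that differs from $\sigma$ only on $U$.
\end{proof}

\section{Spectrum of the NP operator: proof of Theorem \ref{thm3}}\label{secNP}

Write $\chi=\chi_D$, $\chi'=1-\chi$ and $S=I-2P$. Both $S$ and $\chi-\chi'$ are involutions of $L^p(\R^d;\C^d)$. By Corollary \ref{norm}, the operator $M=(\chi-\chi')S$ and its inverse $S(\chi-\chi')$ have norm at most $p^*-1$. So the spectrum of $M$ lies in the annulus $(p^*-1)^{-1}\le|z|\le p^*-1$. Moreover,
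\[
M+M^{-1}=2\chi S\chi-2\chi'S\chi' .
\]
This operator commutes with $\chi$ and equals $4\Ncal_D$ on $L^p(D;\C^d)$. The function $(z+1/z)/4$ maps the annulus onto $\mathcal E_p$. The first assertion of the theorem follows from the spectral mapping theorem.

Now let $D$ be a Lipschitz domain. The space $X_p$ consists of the bounded functionals on traces of $W^{1,p'}(D)$ that annihilate constants. Let $H_p$ be the space of divergence-free fields in $L^p(D;\C^d)$, and let $\gamma:H_p\to X_p$ be the normal trace,
\[
(\gamma f)(\psi)=\int_Df\cdot\nabla\psi .
\]
The map $\gamma$ is onto, by Poincar\'e's inequality and the Hahn--Banach theorem. The single layer potential of $\gamma f$ has gradient $-P(\chi f)$. Its interior normal derivative is $(-\frac12I+\Kcal_D^*)\gamma f$, by the jump relation. Therefore
\[
\Kcal_D^*\,\gamma=\gamma\,\Ncal_D\quad\text{on }H_p .
\]
Both $H_p$ and $\ker\gamma$ are closed and invariant under $\Ncal_D$. They are then invariant under $(\lambda I-\Ncal_D)^{-1}$ for large $|\lambda|$, by the Neumann series. Since $\C\setminus\mathcal E_p$ is connected, analytic continuation extends this to all $\lambda\notin\mathcal E_p$. So $\lambda I-\Kcal_D^*$ is invertible on $X_p\cong H_p/\ker\gamma$ for these $\lambda$.

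It remains to show that $\pm\rho_p$ are attained. By duality we may assume $p>2$. Choose $\Lambda$ so that $q=p$ in \eqref{q2}, and let $k=\Lambda^{\pm1}$. Then
\[
\lambda:=\frac{k+1}{2(k-1)}=\pm\rho_p .
\]
The solution to \eqref{main} with $h=x_1$ satisfies $\nabla u=e_1-(k-1)P(\chi\nabla u)$. So $f=\nabla u|_D$ satisfies
\[
(\lambda I-\Ncal_D)f=\frac{e_1}{k-1}.
\]
If $D$ is a finite union of disjoint closed balls, then $f$ is bounded \cite{LV}. By \eqref{big}, we can choose such a union in the unit cube $U$ with $\|\nabla u\|_{L^p(U)}$ arbitrarily large. Then $\|f\|_p$ is arbitrarily large too, because $P$ is bounded on $L^p$. Thus there are such sets $D_j\subset U$, signs $\lambda_j=(-1)^j\rho_p$, and fields $f_j$ on $D_j$ with
\[
\|f_j\|_p=1,\qquad\|(\lambda_jI-\Ncal_{D_j})f_j\|_p\to0 .
\]

Let $D_j'=2^{-j}e_1+4^{-j}D_j$, and let $D$ be the union of the $D_j'$ over all large $j$. The distance from $D_j'$ to $D\setminus D_j'$ is at least $c2^{-j}$. Transfer $f_j$ to $D_j'$ and normalize it in $L^p$. The kernel of $P$ is $O(|x|^{-d})$, so
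\[
\|Pf_j\|_{L^p(D\setminus D_j')}\le C\,2^{jd/p'}\|f_j\|_1\le C\,2^{-jd/p'} .
\]
As $P$ commutes with translations and dilations, we conclude that $\|(\lambda_jI-\Ncal_D)f_j\|_p\to0$. Hence both $\rho_p$ and $-\rho_p$ are in the spectrum of $\Ncal_D$. \qed

\section{Proof of Lemma \ref{lam}}

By a \emph{splitting} we mean the replacement of an atom in the $(\xi,\eta)$-plane by two atoms on the same horizontal or vertical line, with the same total mass and barycenter. Let
\[
P_t=(t,\ t^{m-1}/\alpha),\qquad\rho=R^{1/n},
\]
where $n$ is so large that $\alpha\rho^{m-1}<1$. We start from the unit mass at $P_1$ and pass from $P_t$ to $P_{\rho t}$ by two splittings.

First split $P_t$ horizontally into $(\beta t,t^{m-1}/\alpha)$ and $(\rho t,t^{m-1}/\alpha)$. The first point lies on $\eta=\Lambda\xi^{m-1}$ by \eqref{abL}. The second receives the fraction $(1-\beta)/(\rho-\beta)$ of the mass.

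Then split the second point vertically into $(\rho t,(\rho t)^{m-1})$, which lies on $\eta=\xi^{m-1}$, and $P_{\rho t}$. The point $P_{\rho t}$ receives the fraction $(\rho^{1-m}-\alpha)/(1-\alpha)$.

By \eqref{rate}, the fraction of the mass of $P_t$ that reaches $P_{\rho t}$ is
\[
\frac{1-\beta}{\rho-\beta}\cdot\frac{\rho^{1-m}-\alpha}{1-\alpha}=1-q(\rho-1)+O((\rho-1)^2)=\rho^{-q}\big(1+O(n^{-2})\big).
\]
After $n$ such steps, split $P_R$ vertically into $(R,R^{m-1})$ and $(R,\Lambda R^{m-1})$. This is possible since $1<1/\alpha<\Lambda$. Let $\nu_R$ be the resulting measure. Then (a) holds.

The mass that reaches $P_{\rho^j}$ is $\rho^{-jq}(1+O(1/n))$, uniformly for $0\le j\le n$. All atoms descending from $P_{\rho^j}$ have $\xi\ge\beta\rho^j$. Given $t\in[1,R]$, take the least $j$ with $\rho^j\ge t$. We obtain (b) if $n$ is large enough.

To prove (c), it suffices to realize one splitting in a bounded open set $U'$ on which the fields have a constant value $(\xi e_1,\eta e_1)$. Let $g$ be a periodic piecewise linear function whose two slopes are the two increments of the splitting. The slopes then occur in the proportions given by the two masses. Let $\zeta\in C_c^\infty(U')$ satisfy $0\le\zeta\le1$ and equal $1$ on an open subset of nearly full measure.

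For a horizontal splitting, add the gradient of $l^{-1}\zeta(x)g(lx_1)$ to the first field. For a vertical splitting, add the divergence-free field
\[
(\p_2\omega,-\p_1\omega,0,\dots,0),\qquad\omega=l^{-1}\zeta(x)g(lx_2),
\]
to the second field. In both cases the added field equals $g'e_1$ on the open set where $\zeta=1$, and it is bounded by $\|g'\|_\infty+1$ for large $l$. So the two new values are taken on open sets whose relative measures are as close as we wish to the required proportions. Repeating the construction in these sets, for each of the $2n+1$ splittings in turn, proves (c). \qed

\begin{thebibliography}{99}
\small
\bibitem{ACKLY} H. Ammari, G. Ciraolo, H. Kang, H. Lee and K. Yun, Spectral analysis of the Neumann--Poincar\'e operator and characterization of the gradient blow-up, arXiv:1206.2074.
\bibitem{As} K. Astala, Area distortion of quasiconformal mappings, Acta Math. 173 (1994).
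\bibitem{AFS} K. Astala, D. Faraco and L. Sz\'ekelyhidi Jr., Convex integration and the $L^p$ theory of elliptic equations, Ann. Sc. Norm. Super. Pisa 7 (2008).
\bibitem{AIPS} K. Astala, T. Iwaniec, I. Prause and E. Saksman, Burkholder integrals, Morrey's problem and quasiconformal mappings, J. Amer. Math. Soc. 25 (2012).
\bibitem{BM} A. Baernstein II and S. Montgomery-Smith, Some conjectures about integral means of $\p f$ and $\bar\p f$, in Complex Analysis and Differential Equations (Uppsala, 1997).
\bibitem{BLY} E. S. Bao, Y. Y. Li and B. Yin, Gradient estimates for the perfect conductivity problem, Arch. Ration. Mech. Anal. 193 (2009).
\bibitem{Bu} D. L. Burkholder, Explorations in martingale theory and its applications, Lecture Notes in Math. 1464, Springer, 1991.
\bibitem{CS} M. J. Colbrook and S. Sadeghi, A counterexample to Kenig's conjecture for the Laplace double-layer operator, arXiv:2609.07947.
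\bibitem{CT} M. Colombo and R. Tione, Non-classical solutions of the $p$-Laplace equation, preprint, 2022.
\bibitem{DLY} H. Dong, Y. Y. Li and Z. Yang, Gradient estimates for the insulated conductivity problem: the non-umbilical case, arXiv:2203.10081.
\bibitem{DY} H. Dong and Z. Yang, Recent developments on elliptic equations from composites, arXiv:2604.03584.
\bibitem{Fa} D. Faraco, Milton's conjecture on the regularity of solutions to isotropic equations, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 20 (2003).
\bibitem{GN} Y. Gorb and A. Novikov, Blow-up of solutions to a $p$-Laplace equation, Multiscale Model. Simul. 10 (2012).
\bibitem{Iw} T. Iwaniec, Extremal inequalities in Sobolev spaces and quasiconformal mappings, Z. Anal. Anwendungen 1 (1982).
\bibitem{IM} T. Iwaniec and G. Martin, Quasiregular mappings in even dimensions, Acta Math. 170 (1993).
\bibitem{IS} T. Iwaniec and C. Sbordone, Quasiharmonic fields, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 18 (2001).
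\bibitem{LN} F. Leonetti and V. Nesi, Quasiconformal solutions to certain first order systems and the proof of a conjecture of G. W. Milton, J. Math. Pures Appl. 76 (1997).
\bibitem{LV} Y. Y. Li and M. Vogelius, Gradient estimates for solutions to divergence form elliptic equations with discontinuous coefficients, Arch. Ration. Mech. Anal. 153 (2000).
\bibitem{Me} N. G. Meyers, An $L^p$-estimate for the gradient of solutions of second order elliptic divergence equations, Ann. Scuola Norm. Sup. Pisa 17 (1963).
\bibitem{ME} N. G. Meyers and A. Elcrat, Some results on regularity for solutions of non-linear elliptic systems and quasi-regular functions, Duke Math. J. 42 (1975).
\bibitem{Mi} G. W. Milton, Modelling the properties of composites by laminates, in Homogenization and Effective Moduli of Materials and Media, Springer, 1986.
\bibitem{OSS} Y. Ouyang, D. Spector and C. B. Stockdale, A dimension-free weak-type $(1,1)$ bound for the vector Riesz transform, preprint, 2026.
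\bibitem{Sv} V. \v Sver\'ak, Examples of rank-one convex functions, Proc. Roy. Soc. Edinburgh Sect. A 114 (1990).
\end{thebibliography}

\end{document}
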